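\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Def}[equation]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C_k}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Unique continuation at cylindrical singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

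\begin{document}

\begin{abstract}
We prove that a mean curvature flow whose rescalings approach a round cylinder faster than every exponential contains the shrinking cylinder as a connected component, provided that none of its blow-up limits is a junction of three or more half-planes. No global graphical assumption is made. In particular, super-exponential convergence never occurs for closed embedded surfaces in $\RR^3$, or for closed mean convex hypersurfaces in any dimension.

With no assumption on blow-up limits, we show that the convergence is either at most exponential, or doubly exponential on a fixed neighborhood of the singular point. We also construct a Brakke flow with junctions for which rigidity fails. Thus the unique continuation conjecture of Sun, Wang and Xue holds for flows without junctions and is false for general unit-regular Brakke flows.
\end{abstract}

\maketitle
\tableofcontents

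\section{Introduction}

This paper concerns the speed at which a mean curvature flow $M_t\subset\RR^{n+1}$ can approach a cylinder. If the flow is singular at the space-time origin, then the \emph{rescaled flow} $\hat M_\tau=e^{\tau/2}M_{-e^{-\tau}}$ moves by
\begin{equation}\label{e:rmcf}
(\partial_\tau X)^\perp=\vec H+\tfrac12X^\perp ,
\end{equation}
and by Huisken's monotonicity formula \cite{H90} it subconverges to a self-shrinker. We consider the case where the limit is the multiplicity one cylinder
\[
\CC=\mathbb S^{m}_{\sqrt{2m}}\times\RR^k,\qquad m=n-k,\quad 1\le k\le n-1 .
\]
The whole rescaled flow then converges to $\CC$ by Colding and Minicozzi \cite{CM15}. The \textbf{unique continuation problem} asks whether it can do so faster than every exponential without being the cylinder.

For the sphere, rates of convergence and unique continuation were studied by Sesum \cite{S08} and Strehlke \cite{S20}. Martin-Hagemayer and Sesum \cite{MS} proved unique continuation at all compact shrinkers, and Daniels-Holgate and Hershkovits \cite{DH} extended this to pairs of flows. For the cylinder, Huang and Zhao \cite{HZ} proved it when $\hat M_\tau$ is a graph over \emph{all} of $\CC$ with small $C^1$ norm. Song \cite{So} obtained an analogous theorem for asymptotically conical shrinkers. Both of these papers also construct incomplete graphs for which unique continuation fails.

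A closed hypersurface is never an entire graph over $\CC$, so these results do not apply to singularities of closed flows. Sun, Wang and Xue \cite[Conjecture 1.6]{SWX} conjectured that unique continuation holds for every unit-regular Brakke flow with finite entropy and without boundary. Their conjecture also allows the cylinder to be replaced by certain $\RR^k$-invariant flows, which they call low spherical flows.

\subsection{Unique continuation without the graphical assumption}

We work in the setting of \cite{SWX}. A \emph{flow} is a unit-regular integral $n$-dimensional Brakke flow $\M=(\mu_t)_{a<t<0}$ in $\RR^{n+1}$ with finite entropy, and $M_t$ is the time slice of its support. Smooth properly embedded flows of finite entropy are examples. A \emph{model flow} is a product $N_t=\Sigma_t\times\RR^k$, $a<t<0$, where $\Sigma_t\subset\RR^{m+1}$ is a smooth closed embedded mean curvature flow and $\Sigma_t/\sqrt{-t}\to\mathbb S^m_{\sqrt{2m}}$ smoothly. The shrinking cylinder and the low spherical flows are model flows.

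When $\hat M_\tau\to\CC$, which always means locally smoothly and with multiplicity one, we denote by $v$ and $\varphi$ the graph functions of $\hat M_\tau$ and $\hat N_\tau$ over $\CC$. On any bounded set they are defined for large $\tau$.

\begin{Def}\label{d:junction}
A \emph{junction} is a stationary varifold which is a sum of three or more half-hyperplanes, not necessarily distinct, with a common boundary. A \emph{blow-up limit} of $\M$ is a limit, on the time interval $(-\infty,0)$, of parabolic rescalings of $\M$ by factors $r_i^{-1}\to\infty$ about points $(X_i,t_i)$ with $t_i\le0$ and $\inf t_i>a$. The flow is \emph{junction-free} if no blow-up limit is a static junction.
\end{Def}

Note that a hyperplane of multiplicity at least two is a junction. Our first main result is the following.

\begin{Thm}\label{t:main}
Let $\M$ be a junction-free flow with $\hat M_\tau\to\CC$, and let $N_t$ be a model flow. Suppose that for some nonempty bounded open set $\Omega\subset\CC$,
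\begin{equation}\label{e:hyp}
\liminf_{\tau\to\infty}\ e^{\alpha\tau}\int_\Omega|v-\varphi|^2=0\qquad\text{for every }\alpha>0 .
\end{equation}
Then for every $t\in(a,0)$, $N_t$ is a connected component of $M_t$, and near it $\mu_t$ is the area measure of $N_t$. In particular $M_t$ is not compact, and $M_t=N_t$ if $M_t$ is connected.
\end{Thm}

\begin{Rem}
Adding a distant hyperplane to a flow does not affect \eqref{e:hyp}. Hence the conclusion, and likewise the conjecture of \cite{SWX}, can only concern one component. An entire graph with small $C^1$ norm is junction-free, since by interior estimates all its blow-up limits are smooth and of multiplicity one. So the case $\varphi=0$ contains the rigidity theorem of \cite{HZ}.
\end{Rem}

Many flows are known to be junction-free, and for them we obtain an unconditional bound on the rate.

\begin{Cor}\label{c:closed}
Let $\M$ be one of the following.
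\begin{enumerate}
\item The innermost or outermost flow of a closed embedded surface in $\RR^3$. This includes the smooth flow up to the first singular time.
\item The flow of a closed embedded mean convex hypersurface in $\RR^{n+1}$. More generally, any flow with bounded support which is cyclic mod $2$ and whose Gaussian densities at time $0$ are less than $2$.
\item A smooth closed embedded flow in $\RR^{n+1}$ with $|A|\le C/\sqrt{-t}$.
\end{enumerate}
If $\hat M_\tau\to\CC$, then for every model flow there is $\alpha$ such that, for every nonempty bounded open set $\Omega\subset\CC$,
\begin{equation}\label{e:lower}
\int_\Omega|v-\varphi|^2\ge e^{-\alpha\tau}\qquad\text{for all large }\tau .
\end{equation}
\end{Cor}

In (1) and (2), time $0$ may be any singular time. Thus the super-exponential case of the trichotomy \cite[Theorem 1.4]{SWX} does not occur for these flows. Theorem \ref{t:main} rests on a local statement which holds for \emph{every} flow.

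\begin{Thm}\label{t:local}
Let $\M$ be a flow with $\hat M_\tau\to\CC$, and let $N_t$ be a model flow. Then exactly one of the following holds.
\begin{enumerate}
\item There is $\alpha$ such that \eqref{e:lower} holds for every nonempty bounded open set $\Omega\subset\CC$.
\item There is $c>0$ such that for large $\tau$, in the ball of radius $ce^{\tau/2}$, $\hat M_\tau$ is a multiplicity one normal graph over $\hat N_\tau$ with $C^2$ norm at most $\exp(-ce^{\tau})$.
\end{enumerate}
\end{Thm}

The ball in (2) has fixed size before rescaling, so in that case the singular set contains a flat $k$-disk. In particular, (1) holds at every isolated cylindrical singularity. Theorem \ref{t:local} is a nonlinear counterpart of space-like unique continuation for the heat equation, see \cite{EFV}.

Our approach differs from the spectral decomposition used in \cite{HZ}. We use a frequency function, as in \cite{AN,P96,MS,DH}, but on a graphical region whose size is not known in advance. If the graph has radius $R(\tau)$, the frequency argument bounds the squared Gaussian distance to the model by $Ce^{-R^2/4}$. Conversely, such a bound yields a graph of almost the same radius at later times. This second step uses that the squared distance to a smooth flow is almost a subsolution, an idea we take from the non-concentration estimates of \cite{LSS,SWX1}. Alternating between decay and graphical radius goes back to \cite{CM15}. The new point is that the exponents in the two steps match exactly, so that the losses are summable.

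This shows that the points of infinite order form an open subset of the axis. To show that it is closed, we prove a backward uniqueness estimate on parabolic cones, in the spirit of \cite{ESS,W16}, and combine it with a blow-up argument. Only this last argument uses the absence of junctions.

\subsection{Failure of unique continuation at junctions}

Our second main result shows that the hypothesis on junctions cannot be dropped from Theorem \ref{t:main}. Unlike the examples of \cite{HZ}, the following one has no boundary.

\begin{Thm}\label{t:example}
Let $m=144$ and $k\ge82$. There is a flow on $(-\infty,0)$, cyclic mod $2$ and with connected time slices, which agrees with the multiplicity one shrinking cylinder $\sqrt{-t}\,\CC$ in a backward neighborhood of the space-time origin, but which does not contain $\sqrt{-t}\,\CC$ at any time.
\end{Thm}

So the conjecture of \cite{SWX} fails in its full generality, even when it is read as a statement about one component.

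\begin{Rem}
The example is singular at all times. We do not know whether the hypothesis on junctions can be dropped for \emph{smooth} closed embedded flows when $n\ge3$. By Theorem \ref{t:main}, a counterexample would have a junction as a blow-up limit, which is impossible for $n=2$ by the multiplicity one theorem of Bamler and Kleiner \cite{BK}.
\end{Rem}

\section{Rescaled mean curvature flow over cylinders}

Fix a flow $\M$ and a model flow $N_t$. Finite entropy means that $\mu_t(B_r(X))\le\Lambda r^n$ for all balls and some $\Lambda$. We write $X=(x,y)\in\RR^{m+1}\times\RR^k$ and identify $y$ with $(0,y)$. The \emph{scale} $r$ corresponds to the times $t=-r^2$ and $\tau=-2\log r$. Since $N_t$ is invariant under translations of $\RR^k$, all statements centered at the origin also hold at other points of the axis. The constant $r_0>0$ will be decreased finitely many times, depending on $\M$ and $N_t$. Unless we say otherwise, $C$ depends only on $n$ and $\Lambda$.

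\subsection{Brakke flows}

Put
\[
\Phi_{X_0,t_0}(X,t)=(4\pi(t_0-t))^{-n/2}e^{-\frac{|X-X_0|^2}{4(t_0-t)}},\qquad F(X,r)=\int\Phi_{X,0}\,d\mu_{-r^2}.
\]
Then $F$ is nondecreasing in $r$. For $t\le0$, including $t=0$, $M_t$ is the set of points at which the Gaussian density at time $t$ is at least $1$. We write $\Theta_k$ for the density of $\CC$. We use the following standard facts \cite{B78,I94,Wh97,Wh05}.
\begin{itemize}
\item Flows with a common bound $\Lambda$ subconverge to a flow, and limits of points of the supports lie in the support of the limit.
\item If the limit is smooth with multiplicity one, the convergence is smooth. If it is a static multiplicity one plane, the convergence is smooth up to time $0$.
\item Tangent flows, and blow-downs of ancient flows, have the form $\sqrt{-t}\,V$ for a \emph{shrinker} $V$. This is an integral varifold which is stationary for the weight $e^{-|X|^2/4}$. If $F(0,\cdot)$ is constant, the flow itself has this form.
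\end{itemize}
By a diagonal argument, blow-up limits and blow-downs of a blow-up limit of $\M$ are again blow-up limits of $\M$. In particular, blow-up limits of a junction-free flow are junction-free.

\subsection{The distance to the model}

Let $d(X,t)$ be the signed distance to $N_t$, and let $d_0=d_0(n)$ be small. Fix a smooth nondecreasing function $\chi(s)\le s$ which equals $s$ on $[0,d_0^2]$ and is constant on $[2d_0^2,\infty)$. Define
\[
\psi=\chi\big(d^2/|t|\big),\qquad \Psi(X_0,r)=r^{-n}\int\psi\,e^{-\frac{|X-X_0|^2}{4r^2}}\,d\mu_{-r^2}(X).
\]
Note that $\psi\le1$ and $\Psi\le C$.

\begin{Lem}
There is $C_0(n)$ such that, for $X_0\in\RR^{n+1}$ and $t_0\le0$, the quantity $|t|^{C_0}\int\psi\,\Phi_{X_0,t_0}\,d\mu_t$ is nonincreasing for $-4r_0^2\le t<t_0$. In particular,
\begin{align}
\Psi(X,r)&\le(r'/r)^{2C_0}\,\Psi(X,r')&&\text{for }r\le r'\le2r_0,\label{e:forward}\\
\psi(X,t)&\le(t'/t)^{C_0}\int\psi\,\Phi_{X,t}\,d\mu_{t'}&&\text{for }X\in M_t,\ -4r_0^2\le t'<t<0.\label{e:point}
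\end{align}
\end{Lem}

\begin{proof}
For an $n$-plane $S$ with unit normal $e$, write $\square_S=\partial_t-\tr_S\na^2$. On $\{d^2\le2d_0^2|t|\}$ the function $d$ is smooth and $|\na^2d|\le C|t|^{-1/2}$. Since $N_t$ moves by mean curvature, $|\partial_td-\Delta d|\le C|d|/|t|$ there. Since $\na d$ lies in the kernel of $\na^2d$, we also have $|\na^2d(e,e)|\le C|t|^{-1/2}|\na^Sd|^2$. Therefore
\[
\square_S\,d^2\le Cd^2/|t|+(Cd_0-2)|\na^Sd|^2\le Cd^2/|t| .
\]
This gives $\square_S\psi\le C_0\psi/|t|$ on $\{d^2\le d_0^2|t|\}$. Elsewhere the same inequality holds because $\psi\ge d_0^2$ and $|\square_S\psi|\le C/|t|$. The lemma now follows from the weighted form of Huisken's formula (see \cite{E}),
\[
\frac d{dt}\int\psi\,\Phi\,d\mu_t\le\int(\square_S\psi)\,\Phi\,d\mu_t ,
\]
in which $S$ is the tangent plane.
\end{proof}

Next we move the center. It is important that the radius $R$ is kept up to an additive loss.

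\begin{Lem}\label{l:center}
If $\Psi(0,r)\le e^{-R^2/4}$ and $0<D\le R$, then $\Psi(X_0,r)\le Ce^{-D^2/32}$ for $|X_0|\le(R-D)r$.
\end{Lem}

\begin{proof}
By the area bound, the region $|X-X_0|\ge Dr/2$ contributes at most $Ce^{-D^2/32}$. On its complement $|X|\le(R-D/2)r$, so the complement contributes at most $e^{(R-D/2)^2/4}\Psi(0,r)\le e^{-3D^2/16}$.
\end{proof}

\subsection{Graphical regions}

Let $Q_r(y)=\{(x',y'):|x'|<2\sqrt{2m}\,r,\ |y'-y|<2r\}$. We say that $\M$ is \emph{graphical at $(y,r)$} if, in $Q_r(y)$ and at times near $-r^2$, it is a smooth multiplicity one normal graph over $N_t$. We write $u$ for the graph function of the \emph{rescaled} flow over $\hat N_\tau$, and we measure its norms on $\hat N_\tau$.

\begin{Lem}\label{l:graph}
There is $\ep_1>0$ with the following property. Suppose that $r\le r_0$ and
\begin{equation}\label{e:good}
\Psi(y,2r)\le\ep_1,\qquad F(y,2r)\le\tfrac32\Theta_k .
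\end{equation}
Then either $M_{-r^2}\cap Q_r(y)=\emptyset$ and $F(y,r)<1$, or $\M$ is graphical at $(y,r)$ with $\|u\|_{C^2}\le C\Psi(y,2r)^{1/2}$.
\end{Lem}

\begin{proof}
Consider a sequence $(y_i,r_i)$ with $r_i\to0$, $\Psi(y_i,2r_i)\to0$ and $F(y_i,2r_i)\le\frac32\Theta_k$. Rescale by $r_i^{-1}$ about $(y_i,0)$. By \eqref{e:forward}, a limit flow is supported in $\sqrt{-t}\,\CC$ for $-4<t<0$. By the constancy theorem it has a constant integer multiplicity at almost every time. By the monotonicity of $F$, this multiplicity is nonincreasing and at most $1$. By unit-regularity it cannot drop from $1$ to $0$. So the limit is either empty or the multiplicity one cylinder.

Hence, if $\ep_1$ and $r_0$ are small, either the first alternative holds, or the flow in $Q_{2r}(y)\times[-3r^2,-r^2/2]$ is a graph with small $C^3$ norm. In the latter case \eqref{e:point} with $t'=-4r^2$ gives $u^2\le C\Psi(y,2r)$ there. The interior Schauder estimates finish the proof.
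\end{proof}

\begin{Cor}\label{c:graph}
Let $r\le r_0$ and $F(0,r)\ge1$. Suppose that $\Psi(X,2r)\le\eta\le\ep_1$ for $|X|\le\rho$, and $F(y,2r)\le\frac32\Theta_k$ for $|y|\le\rho$. Then $\M$ is graphical at $(y,r)$ for all $|y|\le\rho$, with $\|u\|_{C^2}\le C\sqrt\eta$, and the graph contains $M_{-r^2}\cap B_\rho$.
\end{Cor}

\begin{proof}
The second alternative of Lemma \ref{l:graph} holds at $y=0$. Neighboring sets $Q_r(y)$ overlap, so it holds for all $|y|\le\rho$. At points of $M_{-r^2}\cap B_\rho$ we have $\psi\le C\eta<d_0^2$ by \eqref{e:point}, provided $\ep_1$ is small. So these points lie in the sets $Q_r(y)$.
\end{proof}

\subsection{The equation and the frequency}

Parametrize $\Sigma_t$ by normal motion. This identifies $\hat N_\tau$ with $\mathbb S^m\times\RR^k$, where $y$ now denotes the rescaled coordinate. Let $g_\tau$ be the induced metric, and put
\[
d\gamma_\tau=e^{-|y|^2/4}\,d\mathrm{vol}_{g_\tau},\qquad\LL=\Delta_{g_\tau}-\tfrac12\,y\cdot\na_y .
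\]
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2(\gamma_\tau)$. The hypersurface $\Sigma_t$ is eventually convex, so it becomes round exponentially fast in $\tau$ \cite{H84,GH}. Hence there is an exponentially decaying function $\beta(\tau)$ such that $|\partial_\tau g_\tau|\le\beta$ and $\big||A_{\hat N_\tau}|^2-\frac12\big|\le\beta$.

A normal graph with $|u|+|\na u|$ small satisfies $\partial_\tau u=\LL u+(|A_{\hat N_\tau}|^2+\frac12)u+\mathcal Q$. The term $\mathcal Q$ is at least quadratic in $(u,\na u,\na^2u)$, is affine in $\na^2u$, and has coefficients independent of $y$. Thus
\begin{equation}\label{e:pde}
|\partial_\tau u-\LL u-u|\le C\big(\beta+\|u\|_{C^2}\big)\big(|u|+|\na u|\big).
\end{equation}
Here $C=C(n)$ for $r\le r_0$. On any other compact time interval, $C$ and the required smallness depend on the model.

\begin{Lem}
Let $w$ have bounded spatial derivatives of all orders, and put $f=\partial_\tau w-\LL w-w$. Wherever $\|w\|\ne0$, the frequency $\kappa=\|\na w\|^2/\|w\|^2$ satisfies
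\begin{equation}\label{e:freq}
\kappa'\le\frac{\|f\|^2}{2\|w\|^2}+C\beta\kappa,\qquad\big|(\log\|w\|)'+\kappa-1\big|\le\frac{\|f\|}{\|w\|}+C\beta .
\end{equation}
\end{Lem}

\begin{proof}
Integration by parts gives
\[
(\|w\|^2)'=2\la w,\partial_\tau w\ra+O(\beta)\|w\|^2,\qquad(\|\na w\|^2)'=-2\la\LL w,\partial_\tau w\ra+O(\beta)\|\na w\|^2 .
\]
The second inequality follows from the first identity. The function $z=\LL w+\kappa w$ is orthogonal to $w$, so
\[
\kappa'\|w\|^2=-2\|z\|^2-2\la z,f\ra+O(\beta)\|\na w\|^2\le\tfrac12\|f\|^2+C\beta\|\na w\|^2.\qedhere
\]
\end{proof}

\section{Local unique continuation}

In this section we prove Theorem \ref{t:local}. We say that $y\in\RR^k$ has \emph{infinite order} if the rescaled flow centered at $(y,0)$ converges to $\CC$ and $\Psi(y,r)=O(r^\lambda)$ as $r\to0$ for every $\lambda$. We abbreviate $\Psi(\tau)=\Psi(0,e^{-\tau/2})$.

\subsection{Points of finite order}

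\begin{Pro}\label{p:finite}
Suppose that $\hat M_\tau\to\CC$ and that the origin does not have infinite order. Then alternative (1) of Theorem \ref{t:local} holds.
\end{Pro}

\begin{proof}
Let $L=\Delta_{\CC}-\frac12y\cdot\na_y+1$. Its eigenfunctions are restrictions of polynomials. Choose $\lambda>0$, not an eigenvalue of $-L$, such that $e^{2\lambda\tau}\Psi(\tau)$ is unbounded. Put $\ell=C_0+2\lambda+1$, regard $\psi$ as a function of the rescaled variables, and define
\[
W(\tau)^2=\sup_{X\in\hat M_\tau}\psi(X,\tau)(1+|X|^2)^{-\ell},\qquad G(\tau)=e^{\lambda\tau}W(\tau).
\]
Since $\Psi\le C_\ell W^2$, the function $G$ is unbounded. By \eqref{e:point} and the area bound,
\begin{equation}\label{e:W}
\psi(X,\tau+s)\le C_\ell\,e^{C_0s}(1+e^{-s}|X|^2)^\ell\,W(\tau)^2\qquad\text{for }s>0,\ X\in\hat M_{\tau+s}.
\end{equation}
In particular, $G(\tau+s)\le C_1G(\tau)$ for $0\le s\le1$ and some $C_1\ge1$. Fix $s_0$ with $2^\ell C_\ell e^{-s_0}\le\frac1{16}$. Then \eqref{e:W} gives
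\begin{equation}\label{e:tail}
\psi(X,\tau)(1+|X|^2)^{-\ell}\le\tfrac1{16}e^{-2\lambda s_0}W(\tau-s_0)^2\qquad\text{for }X\in\hat M_\tau,\ |X|^2\ge e^{s_0}.
\end{equation}

Fix a large initial time $\tau_*$, and call $\tau$ a \emph{record} if $G(\tau)\ge\frac12\sup_{[\tau_*,\tau]}G$. There are arbitrarily large records. Given records $\tau_j\to\infty$, we have $G(\tau_j)\to\infty$, and we consider
\[
w_j(\cdot,s)=(v-\varphi)(\cdot,\tau_j+s)/W(\tau_j).
\]
On bounded sets $|v-\varphi|$ is comparable to $\psi^{1/2}$, and $v-\varphi$ solves a linear equation whose coefficients converge to those of $\partial_s-L$. So a subsequence of $w_j$ converges locally smoothly to a solution $w$ of $\partial_sw=Lw$ on $\CC\times\RR$. This solution has polynomial growth in space, and $|w|\le Ce^{-\lambda s}(1+|X|^2)^{\ell/2}$ for $s\le0$. By \eqref{e:tail}, the supremum defining $W(\tau_j)$ is attained in a fixed ball, so $w\ne0$. Expanding in eigenfunctions and letting $s\to-\infty$, we find that
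\begin{equation}\label{e:sum}
w=\sum_{\omega<\lambda}e^{-\omega s}\phi_\omega,\qquad-L\phi_\omega=\omega\phi_\omega ,
\end{equation}
is a nonzero finite sum.

We claim that the gaps between records are bounded. Otherwise we can choose $\tau_j$ so that $[\tau_j+1,\tau_j+j]$ contains no record. By \eqref{e:sum}, $e^{\lambda s}w$ is unbounded on a fixed compact set as $s\to\infty$. So there is $s>1$ such that, along the subsequence and for large $j$,
\[
G(\tau_j+s)>2C_1G(\tau_j)\ge\sup\nolimits_{[\tau_*,\tau_j+1]}G .
\]
Then $[\tau_j+1,\tau_j+s]$ contains a record, which is a contradiction.

Now let $\tau_j'\to\infty$ be arbitrary. After passing to a subsequence, there are records $\tau_j$ with $\tau_j'-\tau_j\to s\in\RR$. The polynomial $w(\cdot,s)$ does not vanish identically on $\CC$, hence not on $\Omega$. Therefore
\[
e^{2\lambda\tau_j'}\int_\Omega|v-\varphi|^2(\cdot,\tau_j')=G(\tau_j)^2\Big(e^{2\lambda s}\int_\Omega w(\cdot,s)^2+o(1)\Big)\to\infty .
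\]
This proves \eqref{e:lower} with $\alpha=2\lambda$.
\end{proof}

\subsection{Decay from the graphical radius}

The next lemma is the main analytic step.

\begin{Lem}\label{l:key}
There are $\delta_0,R_0>0$, depending only on $n$ and $\Lambda$, with the following property. Let $e^{-\tau_0/2}\le r_0$, and let $R\in C^1([\tau_0,\infty))$ satisfy
\[
R\ge R_0,\qquad1\le R'\le R,\qquad e^{-\tau/2}RR'\text{ is nondecreasing}.
\]
Suppose that for $\tau\ge\tau_0$, $\hat M_\tau$ contains a smooth graph $u$ over $\hat N_\tau\cap\{|y|\le R(\tau)+2\}$ with $\|u\|_{C^2}\le\delta(\tau)\le\delta_0$. Assume that one of the following holds:
\begin{enumerate}
\item[(i)] $\delta$ is integrable and $\Psi(\tau)=O(e^{-\lambda\tau})$ for every $\lambda$;
\item[(ii)] $\Psi(\tau)\le\exp(-e^{\tau/2})$ for large $\tau$.
\end{enumerate}
Then for all $\tau\ge\tau_0$,
\begin{equation}\label{e:key}
\int_{\{|y|\le R(\tau)+1\}}u^2\,d\gamma_\tau\le C\Big(1+e^{R(\tau_0)^2/4}\Psi(\tau_0)\Big)e^{-R(\tau)^2/4}.
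\end{equation}
If the graph has multiplicity one and contains $\hat M_\tau\cap B_{R(\tau)+1}$, the same bound holds for $\Psi(\tau)$.
\end{Lem}

\begin{proof}
We may assume $\beta\le\delta_0$ by decreasing $r_0$, and then $\beta\le\delta$ by increasing $\delta$. Let $w=\zeta(|y|-R(\tau))\,u$, where $\zeta$ is a fixed cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\|w\|^2\le C\Psi$. By \eqref{e:pde}, the function $f=\partial_\tau w-\LL w-w$ satisfies
\[
|f|\le C\delta(|w|+|\na w|)+CR\,\mathbf 1_{\{R+1\le|y|\le R+2\}}.
\]
Put $E=R^2/8$. The last term has norm at most $CR^{1+k/2}e^{-(R+1)^2/8}\le e^{-E}$ if $R_0$ is large. Define
\[
h=\log\|w\|+E,\qquad P=\kappa+8 .
\]
Then $\|f\|/\|w\|\le C\delta(1+\sqrt\kappa)+e^{-h}$, and \eqref{e:freq} gives
\begin{equation}\label{e:P}
P'\le C\delta P+e^{-2h}.
\end{equation}
If $\delta_0$ is small, it follows from \eqref{e:P} and \eqref{e:freq} that, wherever $h\ge0$,
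\begin{equation}\label{e:ode}
P'\le P/4,\qquad|h'-E'+P|\le C_1\sqrt P
\end{equation}
for some $C_1=C_1(n)$. Let $C_2$ be the corresponding constant in Lemma \ref{l:ode}. We claim that $h\le\max\{h(\tau_0),C_2\}$ on $[\tau_0,\infty)$. This claim implies \eqref{e:key}.

If it fails, there is $\tau_1>\tau_0$ with $h(\tau_1)>C_2$ and $h'(\tau_1)\ge0$. By Lemma \ref{l:ode},
\[
h(\tau_1+s)\ge h(\tau_1)-C_2+s>s
\]
for as long as $h\ge0$, and hence for all $s\ge0$. So \eqref{e:ode} holds for all $\tau\ge\tau_1$, and $e^{-2h}$ is integrable. In particular $(\log\|w\|)'\ge-(1+C_1)P$.

In case (i), \eqref{e:P} shows that $P$ is bounded. Then $\|w\|$ decays at most exponentially, which is a contradiction. In case (ii), $P=O(e^{\tau/4})$. Then $-\log\|w\|\le O(e^{\tau/4})$, which is again a contradiction. This proves the claim.

For the last statement, the graph contributes at most $C\|w\|^2$ to the part of $\Psi$ inside $B_{R+1}$. The complement of $B_{R+1}$ contributes at most $CR^ne^{-(R+1)^2/4}\le Ce^{-R^2/4}$.
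\end{proof}

From now on, $\ep_1$ is so small that Lemma \ref{l:graph} gives $\|u\|_{C^2}\le\delta_0$.

\subsection{Points of infinite order}

\begin{Pro}\label{p:infinite}
If the origin has infinite order, then there are $\rho,c>0$ such that for all small $r$,
\[
\Psi(X,r)\le e^{-c/r^2}\quad\text{for }|X|\le\rho,\qquad F(y,r)\le\tfrac32\Theta_k\quad\text{for }|y|\le\rho .
\]
\end{Pro}

\begin{proof}
\textbf{Step 1: a first graphical region.} Let $r$ be small and put $r'=r^{1/5}$. Given $\lambda$, we have $\Psi(0,r')\le(r')^\lambda=:e^{-R^2/4}$ with $R\ge2$. Lemma \ref{l:center} with $D=R/2$ gives $\Psi(X,r')\le C(r')^{\lambda/32}$ for $|X|\le r'$. We fix $\lambda$ large and apply \eqref{e:forward} to obtain $\Psi(X,2r)\le r^2$ for $|X|\le r^{1/5}$. Since $\hat M_\tau\to\CC$, we also have
\begin{equation}\label{e:F}
F(y,s)\le F(y,r^{1/5})\le\tfrac32\Theta_k\qquad\text{for }|y|\le r^{1/5},\ s\le r^{1/5}.
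\end{equation}
So Corollary \ref{c:graph} applies at scale $r$, with radius $r^{1/5}$ and $\eta=r^2$. Now use Lemma \ref{l:key}(i) with $R=r^{-3/4}=e^{3\tau/8}$. It shows that for all small $r$,
\begin{equation}\label{e:first}
\Psi(0,r)\le\exp(-r^{-3/2}/8).
\end{equation}
In particular, condition (ii) of that lemma holds.

\textbf{Step 2: iteration.} Let $r_1$ be small, and put
\[
r_j=2^{1-j}r_1,\qquad\rho_1=\tfrac12r_1^{1/4},\qquad\rho_{j+1}=\rho_j-4r_j^{3/4}.
\]
Then $\rho_j\ge\rho_1/2$ for all $j$. By \eqref{e:F}, $F(y,2r)\le\frac32\Theta_k$ for $|y|\le\rho_1$ and $r\le r_1$. We prove by induction that
\begin{equation}\label{e:induct}
\Psi(0,r)\le e^{-\rho_j^2/4r^2}\qquad\text{for }r=r_j\text{ and }r=2r_j .
\end{equation}
For $j=1$ this follows from \eqref{e:first}. Assume that it holds for $j$.

Apply Lemma \ref{l:center} at scale $2r_j$ with $D=r_j^{-1/4}$, and then apply \eqref{e:forward}. For $|X|\le\rho_j-2r_j^{3/4}$ and $r_j^4\le r\le r_j$ we get
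\[
\Psi(X,2r)\le Cr_j^{-6C_0}\exp(-r_j^{-1/2}/32)\le r^2 .
\]
So Corollary \ref{c:graph} applies at these scales with radius $\rho_j-2r_j^{3/4}$. At scales $r\le r_j^4$ it applies with radius $r^{1/5}$, by Step 1.

Put $\rho'=\rho_j-3r_j^{3/4}$ and $s=2\log(r_j/r)$, and define
\[
R=\frac{\rho'}{r_j}\sqrt{\phi(s)},\qquad\phi(s)=\begin{cases}e^s,&0\le s\le\log4,\\4e^{s/2}-4,&s\ge\log4.\end{cases}
\]
The function $\phi$ is $C^1$, we have $\phi/2\le\phi'\le\phi$, and $e^{-s/2}\phi'$ is nondecreasing. So $R$ is admissible in Lemma \ref{l:key}. Moreover $\phi\le\min\{e^s,4e^{s/2}\}$, and hence
\begin{align*}
r(R+2)&\le\rho'+2r_j\le\rho_j-2r_j^{3/4}&&\text{for }r\le r_j,\\
r(R+2)&\le2\rho'r^{3/8}+2r\le r^{1/5}&&\text{for }r\le r_j^4 .
\end{align*}
Thus the flow is graphical on the required region at all scales $r\le r_j$. At the initial scale $r_j$ we have $e^{R^2/4}\Psi\le1$ by \eqref{e:induct}. At scale $r_{j+1}$ we have $R=\rho'/r_{j+1}$. Lemma \ref{l:key}(ii) therefore gives
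\[
\Psi(0,r_{j+1})\le Ce^{-(\rho')^2/4r_{j+1}^2}\le e^{-\rho_{j+1}^2/4r_{j+1}^2}.
\]
The last inequality holds because $C$ is independent of $j$, while $((\rho')^2-\rho_{j+1}^2)/4r_{j+1}^2\ge r_j^{-1/2}$. The inequality required at scale $2r_{j+1}=r_j$ is already known. This completes the induction.

Finally, apply Lemma \ref{l:center} with $R=\rho_1/2r_j$ and $D=R/2$. It gives $\Psi(X,r_j)\le C\exp(-\rho_1^2/512r_j^2)$ for $|X|\le\rho_1/4$. The intermediate scales are covered by \eqref{e:forward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
If the origin has infinite order, then Proposition \ref{p:infinite} and Corollary \ref{c:graph} give (2). Otherwise Proposition \ref{p:finite} gives (1). The two alternatives clearly exclude each other.
\end{proof}

\section{Unique continuation of junction-free flows}

In this section $\M$ is junction-free, and we prove Theorem \ref{t:main} and Corollary \ref{c:closed}.

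\subsection{Rigidity of shrinkers}

We call a shrinker $V$ \emph{admissible} if $\sqrt{-t}\,V$ is a blow-up limit of $\M$.

\begin{Lem}\label{l:shrinker}
Let $\Gamma$ be $\CC$ or a hyperplane through the origin. If the support of an admissible shrinker $V$ contains a nonempty open subset of $\Gamma$, then $V$ is $\Gamma$ with multiplicity one.
\end{Lem}

\begin{proof}
Let $\sing V$ be the set of points of $\spt V$ near which $V$ is not a smooth hypersurface of multiplicity one. Tangent cones of $V$ are static blow-up limits of $\M$. So a tangent cone with a spine of dimension at least $n-1$ is a multiplicity one plane. By Allard's theorem and Almgren's stratification (see \cite{Wh97}), $\dim\sing V\le n-2$. Hence $\Gamma\setminus\sing V$ is connected. Since $\Gamma$ and the regular part of $V$ are real analytic, it follows that $\Gamma\subset\spt V$.

Subtracting one copy of $\Gamma$ from $V$ leaves a shrinker $V'$. The set $Z=\Gamma\cap\spt V'$ lies in $\sing V$, so $\mathcal H^{n-1}(Z)=0$. We must show that $V'=0$.

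Let $O$ be a component of $\RR^{n+1}\setminus\Gamma$. There is a smooth function $f$ on $O$, with bounded gradient, such that
\[
\LL_Sf:=\tr_S\na^2f-\tfrac12X\cdot\na f<0\qquad\text{for every $n$-plane }S .
\]
Indeed, if $\Gamma$ is a hyperplane, take $f=\dist(\cdot,\Gamma)$, so that $\LL_Sf=-f/2$. Outside $\CC$ take $f=|x|$, so that $\LL_Sf\le m/|x|-|x|/2$. Inside $\CC$ take $f=-|x|^2$, so that $\LL_Sf\le|x|^2-2m$.

Since $\mathcal H^{n-1}(Z)=0$ and the area ratios are bounded, there are compactly supported Lipschitz cutoffs $0\le\zeta_i\le1$ which vanish near $Z$, tend to $1$ almost everywhere for $V'$, and satisfy $\int|\na\zeta_i|e^{-|X|^2/4}\,dV'\to0$. The field $\mathbf 1_O\zeta_i\na f$ is Lipschitz near $\spt V'$, so we may use it in the first variation. This gives
\[
\int_O\zeta_i\,|\LL_Sf|\,e^{-|X|^2/4}\,dV'\le C\int|\na\zeta_i|\,e^{-|X|^2/4}\,dV'\to0 .
\]
Thus $V'$ has no mass in $O$. It has none on $Z$ either, so $V'=0$.
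\end{proof}

We now use the theorem of Wang \cite[Theorem 1.1]{W14}: two smooth, connected, properly embedded self-shrinking hypersurfaces outside a ball, with boundaries on its sphere and asymptotic to the same regular cone, coincide.

\begin{Lem}\label{l:plane}
Let $\Pi$ be a hyperplane through the origin. If the time $0$ slice of a blow-up limit of $\M$ contains $\Pi$, then this blow-up limit is the static plane $\Pi$ with multiplicity one.
\end{Lem}

\begin{proof}
We first treat limits of the form $\sqrt{-t}\,V$, by dimension reduction. Suppose that there are counterexamples. Choose one for which the largest subspace $S\subset\Pi$ of translations preserving $V$ has maximal dimension. If $S=\Pi$, then $V$ is a sum of hyperplanes parallel to $\Pi$. Only $\Pi$ itself is a shrinker, so Lemma \ref{l:shrinker} gives a contradiction.

Hence $S\ne\Pi$. For $e\in\Pi\setminus S$, every tangent flow of $\sqrt{-t}\,V$ at $(e,0)$ comes from an admissible shrinker. It is invariant under $S+\RR e$, and its time $0$ slice contains $\Pi$. By maximality it is the multiplicity one plane $\Pi$. So near $e$ the flow is a smooth graph up to time $0$, and at time $0$ this graph is $\Pi$.

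Write $V=V_1\times S$ and $\Pi=\Pi_1\times S$. By compactness of the unit sphere of $\Pi_1$ and by scaling, $V_1$ contains a smooth graph over the exterior of a ball in $\Pi_1$, and this graph is asymptotic to $\Pi_1$. If $\dim\Pi_1\ge2$, the graph lies in $\Pi_1$ by Wang's theorem. If $\dim\Pi_1=1$, the same holds for an elementary reason. Along a shrinking curve, the curvature times $e^{-|X|^2/4}$ is constant, and the curvature is at most $|X|/2$. So an unbounded shrinking curve is straight. In both cases Lemma \ref{l:shrinker} gives $V=\Pi$, a contradiction.

Now consider a general blow-up limit as in the statement. The time $0$ slice of a blow-down also contains $\Pi$, so the blow-down is $\Pi$ with multiplicity one. By monotonicity $F(0,\cdot)\equiv1$ for the original limit. Hence it is self-similar and equals its blow-down.
\end{proof}

\subsection{Backward uniqueness}

\begin{Pro}\label{p:backward}
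Suppose that $N_{t_1}\subset M_{t_1}$ for some $t_1\in(a,0)$. Then for every $t\in(a,t_1]$, $\mu_t$ agrees near $N_t$ with the area measure of $N_t$.
\end{Pro}

\begin{proof}
Let $t_*\in(a,0)$ be any time with $N_{t_*}\subset M_{t_*}$. Take $X_i\in N_{t_*}$ and $r_i\to0$. After passing to a subsequence, the blow-up limit at $(X_i,t_*)$ contains the plane $\lim T_{X_i}N_{t_*}$ at time $0$. By Lemma \ref{l:plane} it is this static plane, and the convergence is smooth up to time $0$.

It follows that there is $r>0$ with the following property. For $t\in[t_*-r^2,t_*]$, the flow in a uniform neighborhood of $N_t$ is a multiplicity one normal graph over all of $N_t$. Its graph function has small $C^1$ norm and bounded derivatives of all orders, and it vanishes at time $t_*$.

On the corresponding compact interval of rescaled times, \eqref{e:pde} gives $|\partial_\tau u-\LL u-u|\le C'(|u|+|\na u|)$ for some finite $C'$. By \eqref{e:freq}, wherever $\|u\|\ne0$ we have
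\[
\kappa'\le C''(\kappa+1),\qquad|(\log\|u\|)'|\le C''(\kappa+1).
\]
So $\|u\|$ cannot pass from a positive value to $0$. Hence $u\equiv0$ for $t\in[t_*-r^2,t_*]$.

The set of times at which $N_t\subset M_t$ is closed, and we have shown that it is open to the left. So it contains $(a,t_1]$, and the proposition follows.
\end{proof}

\begin{Cor}\label{c:ancient}
If a blow-up limit of $\M$ contains $\sqrt{-t}\,\CC$ at one time $t<0$, then it is the multiplicity one shrinking cylinder.
\end{Cor}

\begin{proof}
The limit is junction-free, so by Proposition \ref{p:backward} it contains the cylinder at all earlier times. Its blow-down then contains $\CC$, and equals $\CC$ by Lemma \ref{l:shrinker}. Thus $F(0,\cdot)\le\Theta_k$.

At the earlier times the cylinder alone accounts for all of $\Theta_k$, so the limit consists of nothing else. At later times the limit stays in the shrinking cylinder, by \eqref{e:point}, which holds at all negative times for this model. It has multiplicity one by the constancy theorem and unit-regularity, as in the proof of Lemma \ref{l:graph}.
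\end{proof}

\subsection{Propagation along the axis}

Let $\UU\subset\RR^k$ be the set of points of infinite order. For $y\in\UU$ define
\[
\sigma(y)=\sup\{s\le r_0:\ \eqref{e:good}\text{ holds for all }r\le s\}.
\]
By Proposition \ref{p:infinite} and Corollary \ref{c:graph}, $\UU$ is open and $\sigma$ is locally bounded away from $0$ on $\UU$. For $y\in\UU$ we have $F(y,r)\ge\Theta_k>1$. So by Lemma \ref{l:graph}, $\M$ is graphical at $(y,r)$ for all $r<\sigma(y)$. For such $r$, let $I(y,r)$ be the unweighted integral of $u^2$ over the part of $\hat N_\tau$ lying above $B_r(y)$ before rescaling.

The next lemma is our estimate on parabolic cones. It does not use the absence of junctions.

\begin{Lem}\label{l:cone}
Let $K\ge K_0:=R_0+6$ and $B_\rho(y_0)\subset\UU$. Write $\Delta(y)=\rho-|y-y_0|$, and suppose that $\sigma\ge\Delta/K$ on $B_\rho(y_0)$. Then
\[
I(y,r)\le C\exp\Big(-\frac{\rho\,\Delta(y)}{32r^2}\Big)\qquad\text{whenever }\Delta(y)\ge8Kr ,
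\]
where $C$ is independent of $K$ and $\rho$.
\end{Lem}

\begin{proof}
We may take $y_0=0$. Apply Lemma \ref{l:key} with
\[
R=\rho/r-K-3,
\]
starting at the scale $r=\rho/3K\le r_0$, where $R=2K-3$. This function is admissible because $R'=(R+K+3)/2$. If $|y|\le(R+2)r$, then $\sigma(y)>r$, so the flow is graphical there. Condition (ii) holds by Proposition \ref{p:infinite}. Thus the left side of \eqref{e:key} is at most $Ce^{K^2-R^2/4}$.

Now let $\Delta=\Delta(y)\ge8Kr$ and put $Y=|y|/r$. Then
\[
R-(Y+1)=\Delta/r-K-4\ge\Delta/2r,\qquad R\ge\rho/2r .
\]
Hence $R^2-(Y+1)^2\ge\rho\Delta/4r^2$. Removing the Gaussian weight, we get
\[
I(y,r)\le C\exp\big(K^2-\rho\Delta/16r^2\big).
\]
Since $K^2\le\rho\Delta/64r^2$, the lemma follows.
\end{proof}

\begin{Lem}\label{l:scale}
There is $K_1\ge K_0$ such that, for every ball $B_\rho(y_0)\subset\UU$ with $\rho\le r_0$, we have $\sigma(y)\ge(\rho-|y-y_0|)/K_1$ on this ball.
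\end{Lem}

\begin{proof}
By exhaustion, it suffices to consider balls whose closures lie in $\UU$. If the lemma fails, there are such balls, with associated functions $\Delta_j$, for which the finite numbers $K_j=\sup\Delta_j/\sigma$ tend to infinity. Choose $z_j$ in the $j$-th ball with $\Delta_j(z_j)\ge K_js_j/2$, where $s_j=\sigma(z_j)$. Then $s_j\le2r_0/K_j\to0$.

Fix $b>0$, and let $|y-z_j|\le bs_j$ and $r=s_j/32$. For large $j$ we have $\Delta_j(y)\ge K_js_j/4=8K_jr$. Lemma \ref{l:cone} with $K=K_j$ then gives
\[
I(y,s_j/32)\le Ce^{-2K_j^2}\to0 .
\]
So a blow-up limit at the points $(z_j,0)$ and scales $s_j$ contains the whole shrinking cylinder at time $-32^{-2}$. By Corollary \ref{c:ancient}, it is the multiplicity one shrinking cylinder.

Consequently $\Psi(z_j,4s_j)\to0$ and $F(z_j,4s_j)\to\Theta_k$ along a subsequence. By \eqref{e:forward} and the monotonicity of $F$, condition \eqref{e:good} holds at $z_j$ for all $r\in[s_j/2,2s_j]$ when $j$ is large. Then $\sigma(z_j)\ge2s_j$, a contradiction.
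\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:hyp} and Proposition \ref{p:finite}, $0\in\UU$.

\textbf{Step 1: $\UU=\RR^k$.} Otherwise there are a ball $B_\rho(y_0)\subset\UU$ with $\rho\le r_0$ and a point $p\in\partial B_\rho(y_0)\setminus\UU$. Put $e=(y_0-p)/\rho$. By Lemmas \ref{l:scale} and \ref{l:cone}, for all small $r$,
\begin{equation}\label{e:edge}
I(p+8K_1re,\,r)\le Ce^{-\rho K_1/4r}.
\end{equation}
For the rescaled flow centered at $(p,0)$, this is an estimate on the fixed open set
\[
\Omega'=\CC\cap\{|y-8K_1e|<1\}.
\]
So the shrinker of every tangent flow at $(p,0)$ contains $\Omega'$. By Lemma \ref{l:shrinker}, every such shrinker is $\CC$ with multiplicity one. Hence the rescaled flow at $(p,0)$ converges to $\CC$. Since $p\notin\UU$, Proposition \ref{p:finite} gives the lower bound \eqref{e:lower} on $\Omega'$. This contradicts \eqref{e:edge}.

\textbf{Step 2: the flow contains the model.} Lemma \ref{l:scale} now gives $\sigma\ge r_0/K_1$ on all of $\RR^k$. For large $\rho$, apply Lemma \ref{l:cone} with $y_0=0$ and $K=\rho K_1/r_0$. We obtain
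\[
I(y,r)\le Ce^{-\rho^2/64r^2}\qquad\text{for }|y|\le\rho/2,\quad r\le r_0/16K_1 .
\]
Letting $\rho\to\infty$ shows that $u\equiv0$ at these scales. Thus $N_t\subset M_t$ for all $t$ close to $0$, and Proposition \ref{p:backward} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:closed}]
The slices $M_t$ are compact. By Theorems \ref{t:main} and \ref{t:local}, it suffices to show that $\M$ is junction-free on some interval $(a,0)$.

(1) By \cite[Theorems 1.1 and 1.2]{BK}, these flows and all their blow-up limits are almost regular. In particular, every blow-up limit is smooth and of multiplicity one at almost every time. So it is not a static junction.

(2) By compactness, monotonicity and upper semicontinuity, there is $\ep>0$ such that all Gaussian density ratios at scales below $\ep$, centered at times in $[-\ep,0]$, are at most $2-\ep$. A junction of $q$ half-planes has density $q/2$, so only $q=3$ could occur. This is impossible for flows which are cyclic mod $2$ \cite[Corollary 4.5]{Wh09}. Mean convex flows are cyclic, and their tangent flows are multiplicity one planes, spheres and cylinders \cite{Wh00,Wh03,Wh15}. These have density less than $2$.

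(3) We recall a standard argument, see \cite[Section 3.2]{Ma}. For small $\ep$, intrinsic balls of radius $2\ep\sqrt{-t}$ are almost flat graphs. Let $D(t)$ be the least Euclidean distance between two points at intrinsic distance at least $\ep\sqrt{-t}$. Whenever $D(t)<\frac\ep2\sqrt{-t}$, this minimum is attained at interior pairs, so $D$ is nondecreasing there by the maximum principle. Hence $D(t)\ge c\sqrt{-t}$ for some $c>0$. Together with the curvature bound, this shows that every blow-up limit is smooth and of multiplicity one.
\end{proof}

\section{A counter-example with junctions}

In this section we prove Theorem \ref{t:example}. It suffices to treat $k=82$, since we can take products with lines. We work in $\RR^{145}\times\RR^{82}$, where $\CC=\{|x|^2=288\}$. The idea is to change the multiplicity of $\CC$ across explicit junctions. We use two kinds of junctions, which change it by the coprime amounts $5$ and $3$.

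Let $P$ be an orthogonal projection of $\RR^{82}$ of rank $q+1$, where $q\ge1$. Consider
\[
T_P=\{y:|Py|^2<2q\},\qquad Z_P=\{|Py|^2=2q\},\qquad Y_P=\{q|x|^2=144|Py|^2\}.
\]
The hypersurface $Z_P$ is a round shrinking cylinder. The hypersurface $Y_P$ is the minimal cone over a product of spheres, times $\ker P$. So both are shrinkers. The three hypersurfaces $\CC$, $Z_P$ and $Y_P$ meet along
\[
\Gamma_P=\{|x|^2=288,\ |Py|^2=2q\}.
\]
Along $\Gamma_P$, put $e_1=x/|x|$ and $e_2=Py/|Py|$. The three pieces
\[
\CC\cap\{y\in T_P\},\qquad Z_P\cap\{|x|^2<288\},\qquad Y_P\cap\{|x|^2>288\}
\]
have boundary $\Gamma_P$. Their outward conormals are, respectively,
\[
e_2,\qquad e_1,\qquad-\frac{12e_1+\sqrt q\,e_2}{\sqrt{144+q}} .
\]
If we give the pieces multiplicities proportional to $(\sqrt q,12,\sqrt{144+q})$, the conormals cancel, and the sum $J_P$ is stationary for the Gaussian weight. We use two cases in which the multiplicities can be integers:
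\[
q=25\ \text{ with multiplicities }(5,12,13),\qquad\qquad q=81\ \text{ with multiplicities }(3,4,5).
\]
In the second case $P$ is the identity $\mathrm I$, and $T_{\mathrm I}$ is the ball $B=\{|y|^2<162\}$.

\begin{proof}[Proof of Theorem \ref{t:example}]
Every point of $\RR^{82}$ lies in the kernel of some projection of rank $26$. So finitely many of the corresponding open tubes $T_P$ cover $\overline B$. Among these, choose a minimal family $T_{P_1},\dots,T_{P_l}$ which covers $B$ up to a null set. By minimality, some nonempty open subset of $B$ is covered exactly once. Define
\[
V=\CC+\sum_{i=1}^lJ_{P_i}-2J_{\mathrm I}+8Z_{\mathrm I}+10Y_{\mathrm I}.
\]
The multiplicities on $Z_{\mathrm I}$ are $0$ and $8$, and those on $Y_{\mathrm I}$ are $10$ and $0$. On $\CC$ the multiplicity is
\[
\theta(y)=1+5\sum_i\mathbf 1_{T_{P_i}}(y)-6\cdot\mathbf 1_B(y).
\]
This is nonnegative almost everywhere, and it vanishes on a nonempty open set. Hence $V$ is a shrinker with bounded area ratios whose support does not contain $\CC$.

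The family $\sqrt{-t}\,V$ is an integral Brakke flow of finite entropy. It is unit-regular by Allard's theorem. It is cyclic mod $2$ because the multiplicities of each $J_P$ have even sum.

Its support is connected. Indeed, it contains the connected set $\CC\cap\{y\notin B\}$, and this set meets each of the connected sets $\Gamma_{P_i}$ and $\Gamma_{\mathrm I}$. Every remaining piece is attached to one of these.

Finally, choose $y_0$ with $P_iy_0\ne0$ for all $i$. The point $(0,y_0)$ lies on none of the cones $Y_{P_i}$ and $Y_{\mathrm I}$. For $t$ close to $0$, it has a fixed neighborhood which misses the rescaled cylinders $\sqrt{-t}\,Z_{P_i}$ and $\sqrt{-t}\,Z_{\mathrm I}$, and on which $\theta(y/\sqrt{-t})=1$. In this neighborhood the flow is the multiplicity one shrinking cylinder. Translating $y_0$ to the origin completes the proof.
\end{proof}

\appendix

\section{An ODE lemma}

The following lemma was used in the proof of Lemma \ref{l:key}. The point is that $C_2$ does not depend on the size of $E'$.

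\begin{Lem}\label{l:ode}
For every $C_1>0$ there is $C_2>0$ with the following property. Let $h,P,E$ be $C^1$ functions on $[\tau_1,T)$ such that $P>0$, $E'\ge1$ and $e^{-\tau/2}E'$ is nondecreasing. Suppose that
\[
P'\le P/4,\qquad|h'-E'+P|\le C_1\sqrt P,\qquad h'(\tau_1)\ge0 .
\]
Then $h(\tau_1+s)\ge h(\tau_1)+s-C_2$ for $0\le s<T-\tau_1$.
\end{Lem}

\begin{proof}
Put $A=E'(\tau_1)\ge1$. At $\tau_1$ we have $P\le A+C_1\sqrt P$, so $\sqrt{P(\tau_1)}\le\sqrt A+C_1$. Let $C_3=2C_1^2+3C_1+1$. At time $\tau_1+s$,
\[
P+C_1\sqrt P+1\le e^{s/4}\big(A+C_3\sqrt A\big),\qquad E'\ge Ae^{s/2}\ge e^{s/4}\big(A+As/4\big).
\]
Therefore
\[
h'(\tau_1+s)-1\ge e^{s/4}\sqrt A\,\big(\sqrt A\,s/4-C_3\big).
\]
The right side is negative only for $s<4C_3/\sqrt A$, and there it is at least $-C_3e^{C_3}\sqrt A$. Integration gives the lemma with $C_2=4C_3^2e^{C_3}$.
\end{proof}

\end{document}
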